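\documentclass[11pt,reqno]{amsart}
\usepackage{amsmath,amssymb}

\newcommand{\BB}{\{0,1\}}
\newcommand{\eps}{\varepsilon}
\newcommand{\Vars}{\mathrm{Vars}}
\newcommand{\cl}{\mathrm{cl}}
\newcommand{\cD}{\mathcal{D}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\cG}{\mathcal{G}}
\newcommand{\cJ}{\mathcal{J}}
\newcommand{\cR}{\mathcal{R}}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{definition}{Definition}[section]

\title[Generators beyond Quadratic Stretch]{Resolution Lower Bounds for Nisan--Wigderson Generators beyond Quadratic Stretch}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We consider resolution proofs that a given string lies outside the range of a
Nisan--Wigderson generator with $n$ seed bits and $m$ outputs. We use the
functional encoding of Alekhnovich, Ben-Sasson, Razborov and Wigderson, which has
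an extension variable for every function of the $\Delta$ seed bits read by any one
output. The known lower bounds for this encoding are trivial once $m\ge n^2$. We
pass this barrier. For every constant $\eps>0$, a random dependency graph and any
sufficiently robust base functions, resolution needs size $2^{n^{1-\eps}}$ in each
of the following cases, where $\gamma>0$ is a suitable constant:
\begin{enumerate}
\item $m$ is any fixed polynomial in $n$, and $\Delta$ lies anywhere between a
large constant and $n^{\gamma}$.
\item $m\le n^{\gamma\log n/\log\log n}$, and $\Delta\ge\log^2n$ is
polylogarithmic.
\end{enumerate}
\end{abstract}
\keywords{Propositional proof complexity, Resolution, Pseudorandom generators,
Extension variables}
\subjclass[2020]{03F20, 68Q17}
\maketitle

\section{Introduction}\label{secIntro}

A map $G:\BB^n\to\BB^m$ with $m>n$ misses at least half of all $m$-bit strings.
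It is \emph{hard} for a proof system if the system cannot efficiently prove, for
any string $b$, that $b$ is missed. The standard candidates are the
Nisan--Wigderson generators~\cite{NW94}, whose $i$th output is a function $g_i$ of
a small set $J_i$ of seed bits. Our goal is to show that such generators are hard
for resolution when $m$ is an arbitrary polynomial in $n$, however the
computation of the $g_i$ is written down.

The last requirement is the source of the difficulty. In the \emph{functional
encoding}~\cite{ABRW04}, every Boolean function of the bits in $J_i$ has a
variable of its own. A single clause can then say something about each of the $m$
outputs. The usual way to remove such a clause is to apply a random restriction
that satisfies one of its literals. Since a literal may depend on all of $J_i$,
the restriction has to fix whole outputs, and it can fix only about $n$ of them.
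A clause that mentions $n$ outputs is therefore hit about $n^2/m$ times, which is
useless for $m\ge n^2$.

We start instead from the case distinction that Dershowitz and
Tzameret~\cite{DT07} use to refute 3CNF formulas under a promise. Either a few
variables meet all the clauses of a formula, and one can branch on these
variables, or the formula has many disjoint clauses, and then its satisfying
assignments are so few that they can be \emph{discarded}. In~\cite{DT07} this is
applied to the input formula, in order to build a short refutation. We apply it to
every line of a given refutation, in order to show that the refutation is long.

Let us describe the argument informally. A partial assignment to $J_i$
\emph{blocks} a clause $C$ if none of its completions both produces the output bit
$b_i$ and falsifies the literals of $C$ that belong to output $i$. We discard all
seeds outside a random subcube, chosen so that most of each $J_i$ remains free.
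For each line $C$, consider the blocking assignments that need only a few more
bits to be set. One of two things happens, except with exponentially small
probability:
\begin{enumerate}
\item the subcube itself blocks $C$, so that no remaining seed both solves the
equations and falsifies $C$; or
\item these blocking assignments have a small cover, on which we can branch.
\end{enumerate}
In the second case a few seed bits settle all of them. The clause may still
mention every output. However, in an expander only a few bits of an output are
assigned before we attend to that output, and by then a few bits can no longer
block $C$. This lets us walk from the empty clause to an axiom while remembering
few seed bits, and we reach a contradiction.

\subsection{Background and Motivation}\label{secBG}

Generators were introduced into proof complexity by Alekhnovich, Ben-Sasson,
Razborov and Wigderson~\cite{ABRW04} and by Kraj\'i\v{c}ek~\cite{Kra01}. Large
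stretch is a central concern of this theory, since a generator with very large
stretch is what is needed to show that circuit lower bounds are hard to prove.

For the functional encoding with $|J_i|=\Delta$, the bound of~\cite{ABRW04} is
obtained from the size-width tradeoff~\cite{BW01} and is roughly
$\exp\bigl(n^2/(m2^{2^\Delta})\bigr)$. Sokolov~\cite{Sok22} introduced
\emph{heavy width} and greatly improved the dependence on $\Delta$, obtaining
exponential bounds for $\Delta$ up to $\log^{2-\delta}n$. His exponent still
contains the factor $n^2/m$. To the best of our knowledge, no superpolynomial
bound for this encoding was known for any $m\ge n^2$, even with constant $\Delta$.

The quadratic barrier has been passed in other settings. Razborov~\cite{Razb15}
reached $m=n^{\Omega(\log n)}$, even for $k$-DNF resolution, when the $g_i$ are
parities and the extension variables are their partial sums in a fixed order.
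Garl\'ik, Gryaznov, Ren and Tzameret~\cite{GGRT26} obtain generators of a
different kind from the weak rank principle. For the weak pigeonhole principle the
barrier was overcome by Pitassi and Raz~\cite{PR04}, Raz~\cite{Raz04} and
Razborov~\cite{Razb03}; see also de Rezende, Nordstr\"om, Risse and
Sokolov~\cite{dRNRS20}. The pseudo-width method of those papers exploits the fact
that different pigeons have different variables, whereas the outputs of a
generator share theirs.

Several ingredients of our proof have earlier sources. The idea of charging a
clause only for the parts on which it is nearly forced comes from pseudo-width and
heavy width. The dichotomy between hitting sets and disjoint clauses is older
than~\cite{DT07}; see~\cite{Hir98,Tre04}. Its iterated use under a random
restriction is due to Segerlind, Buss and Impagliazzo~\cite{SBI04}, and was
sharpened in~\cite{Razb15}. Our weighted packings are a form of the spread
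measures of~\cite{ALWZ21,FKNP21}. Lovett, Wu and Zhang~\cite{LWZ19} bound the
\emph{expected} number of useful terms of a DNF after a mild restriction. We need
a related statement with an exponential tail, which is Theorem~\ref{thmDich}
below. Closures in expanders go back to Alekhnovich and Razborov~\cite{AR03}.

\subsection{Results}

A function is \emph{$\ell$-robust} if it cannot be made constant by fixing fewer
than $\ell$ inputs. For example, parity is $\Delta$-robust and majority is
$\lfloor\Delta/2\rfloor$-robust. In both results below, the sets $J_i$ are
independent random $\Delta$-subsets of the seed bits. With probability $1-o(1)$,
the conclusion holds simultaneously for all $\ell$-robust base functions and all
$b\in\BB^m$.

\subsubsection*{Main Result 1}
For all constants $c\ge1$ and $0<\eps<1$ there are constants $\ell_0$ and
$\gamma>0$ with the following property. If $m\le n^c$ and
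$\ell_0\le\ell\le\Delta\le n^\gamma$, then every resolution refutation of the
functional encoding of $G(x)=b$ has size at least $2^{n^{1-\eps}}$.

\subsubsection*{Main Result 2}
For all constants $d\ge2$ and $0<\eps<1$ there is a constant $\gamma>0$ such that
the same lower bound holds when $m\le n^{\gamma\log n/\log\log n}$ and
$\log^2n\le\ell\le\Delta\le\log^dn$.

\medskip
For constant $\Delta$, the formulas in Main Result 1 have polynomial size. At the
other end of its range, it improves the degree allowed in~\cite{Sok22} from
polylogarithmic to polynomial. The exponent is close to optimal, because trying
all seeds gives a refutation of size $2^{O(n)}$. Both results follow from a lower
bound for arbitrary expanders, Theorem~\ref{thmMain}, and both apply to every
encoding whose extension variables are local to single outputs.

Section~\ref{secPre} contains the definitions. The dichotomy is proved in
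Section~\ref{secDich}, the general lower bound in Section~\ref{secLB}, and the two
main results in Section~\ref{secRandom}.

\section{Preliminaries}\label{secPre}

\subsection{Notations}

Logarithms are to base $2$, and $[m]=\{1,\ldots,m\}$. The \emph{seed variables}
are $X=\{x_1,\ldots,x_n\}$. A \emph{term} is a set of literals over $X$ containing
no complementary pair, and we identify it with the partial assignment that makes
these literals true. We write $\Vars(T)$ for the variables of $T$, and $T|_W$ for
the part of $T$ on a set $W$ of variables. Two terms are \emph{compatible} if
their union is a term.

For $0<\phi\le1$, let $\cR_\phi$ be the distribution on terms in which each
variable is independently assigned a uniform value with probability $\phi$, and is
otherwise left \emph{free}.

\subsection{Resolution}

A \emph{resolution refutation} of a CNF formula is a sequence of clauses ending in
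the empty clause $\Box$. Each clause is a clause of the formula, or contains an
earlier clause (\emph{weakening}), or has the form $A\vee B$ for earlier clauses
$A\vee y$ and $B\vee\neg y$ (\emph{resolution}). The \emph{size} of the refutation
is its number of clauses.

\subsection{Generators and Their Encodings}

Let $\cJ=(J_1,\ldots,J_m)$ be a sequence of subsets of $X$, each of size $\Delta$.
For $I\subseteq[m]$ put $J(I)=\bigcup_{i\in I}J_i$. A \emph{system on $\cJ$} is a
sequence $P=(P_1,\ldots,P_m)$, where $P_i$ is a set of assignments to $J_i$. The
statement $G(x)=b$ for a Nisan--Wigderson generator is the system with
$P_i=g_i^{-1}(b_i)$.

\begin{definition}[Robustness]
The system $P$ is \emph{$\ell$-robust} if, for every $i$, each term $T$ with
$\Vars(T)\subseteq J_i$ and $|T|<\ell$ is contained in a member of $P_i$.
\end{definition}

If all the $g_i$ are $\ell$-robust, then so is the system $G(x)=b$, for every $b$.

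Call a Boolean function of $X$ \emph{local to $i$} if it depends only on variables
in $J_i$.

\begin{definition}[Local encodings]\label{defEnc}
A \emph{local encoding} of $P$ is a CNF formula in which every variable $y$ stands
for a function $f_y$ that is local to some index, and in which every clause $C$
has the following property. For some $i$, all functions occurring in $C$ are local
to $i$, and every assignment in $P_i$ makes some literal of $C$ true.

The \emph{functional encoding}~\cite{ABRW04} has one variable for each function
that is local to some index, and contains all clauses with this property.
\end{definition}

The functional encoding is satisfiable if and only if $P$ has a solution. Another
example of a local encoding is obtained by choosing a circuit for each $g_i$ and
introducing a variable for each gate.

\subsection{Expanders and Closures}

\begin{definition}[Expansion]
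Let $\lambda\ge1$ be an integer. We call $\cJ$ an \emph{$(r,\lambda)$-expander} if
$|J(I)|\ge(\Delta-\lambda)|I|$ for every $I\subseteq[m]$ with $|I|\le r$. A set
$Q\subseteq X$ is then called \emph{small} if $|Q|\le\lambda r/2$.
\end{definition}

The next lemma is a version of a standard construction. Its proof is in the
Appendix.

\begin{lemma}\label{lemClosure}
Let $\cJ$ be an $(r,\lambda)$-expander with $r\ge2$ and $\Delta\ge4\lambda$. To
every small $Q$ one can assign a set $\cl(Q)\subseteq[m]$ so that, with
$Z(Q):=Q\cup J(\cl(Q))$, the following hold.
\begin{enumerate}
\item $|\cl(Q)|\le|Q|/\lambda$.
\item If $Q\subseteq Q'$ and $Q'$ is small, then $\cl(Q)\subseteq\cl(Q')$.
\item Every nonempty $K\subseteq[m]\setminus\cl(Q)$ with $|K|\le r/2$ contains an
index $i$ such that
$\bigl|J_i\cap\bigl(Z(Q)\cup J(K\setminus\{i\})\bigr)\bigr|<4\lambda$.
\end{enumerate}
\end{lemma}

Taking $K=\{i\}$ in (3) gives
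\begin{equation}\label{eqOutside}
|J_i\cap Z(Q)|<4\lambda\qquad\text{for every } i\notin\cl(Q).
\end{equation}
In particular, $J_i\subseteq Q$ implies $i\in\cl(Q)$.

\section{Discarding Assignments: A Dichotomy}\label{secDich}

Throughout this section we fix integers $\Delta,\kappa\ge1$ and a real
$0<\phi\le1/2$, and we put
\[
\eta=\frac{\phi}{4\Delta\kappa},\qquad\Theta=\frac{\kappa}{\eta}.
\]
For a family $\cD$ of terms and a term $\rho$, the \emph{short residues} of $\cD$
form the family
\[
\cD[\rho]=\{\,T\setminus\rho\;:\;T\in\cD\text{ is compatible with }\rho,\
|T\setminus\rho|\le\kappa\,\}.
\]

\begin{definition}[Cover]
A \emph{$v$-cover} of a family $\cF$ of terms is a family $\cG$ of nonempty terms,
each contained in some member of $\cF$, such that:
\begin{enumerate}
\item every member of $\cF$ contains a member of $\cG$; and
\item for every $j$, at most $v\Theta^j$ members of $\cG$ have size $j$.
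\end{enumerate}
\end{definition}

\begin{theorem}\label{thmDich}
Let $\cD$ be a family of terms of size at most $\Delta$ over at most $n$
variables, and let $u\ge1$ be an integer. For $\rho\sim\cR_\phi$, with probability
at least $1-n2^{-u}$, either $\rho$ contains a member of $\cD$, or $\cD[\rho]$ has
a $16u$-cover.
\end{theorem}

The bound on the cover does not involve the number of terms in $\cD$. This is what
will make our lower bound nearly independent of $m$.

We derive the theorem from three lemmas. The first is a weighted form of the
dichotomy between hitting sets and disjoint clauses. A \emph{packing} of $\cF$ is
a function $\nu:\cF\to[0,\infty)$ such that
\begin{equation}\label{eqPack}
\sum_{T\supseteq H}\nu(T)\le\eta^{|H|}\qquad\text{for every nonempty term }H.
\end{equation}
Its \emph{weight} is $\sum_T\nu(T)$.

\begin{lemma}\label{lemPack}
Let $\cF$ be a family of nonempty terms of size at most $\kappa$, and let $v>0$.
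Then $\cF$ has a packing of weight at least $v$, or it has a $v$-cover.
\end{lemma}

\begin{proof}
The packings form a compact set. Take a packing $\nu$ of maximum weight, and
suppose that this weight is less than $v$. Let $\cG$ consist of the terms $H$ for
which \eqref{eqPack} is an equality. Each of them lies in a member of $\cF$. Every
$T\in\cF$ contains a member of $\cG$, since otherwise $\nu(T)$ could be increased.
If $N_j$ members of $\cG$ have size $j$, then
\[
N_j\,\eta^j=\sum_{H\in\cG,\,|H|=j}\ \sum_{T\supseteq H}\nu(T)
\le\binom{\kappa}{j}\sum_T\nu(T)\le\kappa^jv.
\]
Hence $N_j\le v\Theta^j$.
\end{proof}

A heavy packing means that a few more random values are reasonably likely to
complete many disjoint terms.

\begin{lemma}\label{lemSprinkle}
Let $\cF$ be a family of nonempty terms of size at most $\kappa$, over at most $n$
variables, with a packing of weight at least $16u$. Let $\sigma\sim\cR_{2\delta}$,
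where $\kappa\eta\le\delta\le1/2$. With probability at least $1/n$, the term
$\sigma$ contains $u$ pairwise disjoint members of $\cF$.
\end{lemma}

\begin{proof}
Let $\nu$ be the packing. A term $T$ is contained in $\sigma$ with probability
$\delta^{|T|}$. Independently of $\sigma$ and of each other, \emph{mark} the
members $T$ of $\cF$ with probabilities $\nu(T)/(4\delta^{|T|})$. These numbers
are at most $1$, by \eqref{eqPack} with $H=T$. Call $T$ \emph{selected} if it is
marked and contained in $\sigma$. This has probability $\nu(T)/4$.

Condition on $T$ being selected. Another member $T'$ is then selected with
probability at most $\nu(T')\delta^{-|T\cap T'|}/4$. Grouping the members $T'$ by
$H=T\cap T'$, we see that the expected number of other selected members that meet
$T$ is at most
\[
\frac14\sum_{\emptyset\ne H\subseteq T}\Bigl(\frac{\eta}{\delta}\Bigr)^{|H|}
\le\frac14\Bigl(\bigl(1+\tfrac1\kappa\bigr)^{\kappa}-1\Bigr)<\frac12.
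\]
So with probability at least $\nu(T)/8$, the term $T$ is selected and meets no
other selected member.

Let $Y$ be the largest number of pairwise disjoint members of $\cF$ contained in
$\sigma$. Summing over $T$ gives $\mathbb{E}[Y]\ge2u$. Since $Y\le n$, we also
have $\mathbb{E}[Y]\le u+n\Pr[Y\ge u]$, and the lemma follows.
\end{proof}

The third lemma looks at the same experiment in reverse. Removing a few random
values is very unlikely to destroy many terms in disjoint ways while also
destroying all the others.

\begin{lemma}\label{lemThin}
Fix a term $\pi$ and a family $\cD$ of terms of size at most $\Delta$. Obtain
$\rho$ from $\pi$ by deleting each literal independently with probability
$1/(2\Delta)$. Let $E$ be the event that $\rho$ contains no member of $\cD$, while
$\pi$ contains members $T_1,\ldots,T_u$ of $\cD$ for which the sets
$T_k\setminus\rho$ are pairwise disjoint. Then $\Pr[E]\le2^{-u}$.
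\end{lemma}

\begin{proof}
Order the members of $\cD$ that are contained in $\pi$. Call a sequence of
literals $(z_1,\ldots,z_u)$ \emph{admissible} if each $z_t$ belongs to the first
of these members that avoids $z_1,\ldots,z_{t-1}$. There are at most $\Delta^u$
admissible sequences, and each consists of distinct literals of $\pi$.

Suppose that $E$ occurs. We construct an admissible sequence of deleted literals.
Assume that $z_1,\ldots,z_{t-1}$ have been chosen, with $t\le u$. A deleted
literal lies in at most one of $T_1,\ldots,T_u$, so some member of $\cD$ contained
in $\pi$ avoids all the chosen literals. The first such member is not contained in
$\rho$, so it has a deleted literal, which we take as $z_t$.

It follows that $\Pr[E]\le\Delta^u(2\Delta)^{-u}=2^{-u}$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thmDich}]
Let $q=1/(2\Delta)$ and $\phi'=\phi/(1-q)\le1$. Draw $\pi\sim\cR_{\phi'}$, and
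obtain $\rho$ by deleting each literal of $\pi$ independently with probability
$q$. Then $\rho\sim\cR_\phi$. Given $\rho$, the term $\sigma=\pi\setminus\rho$ has
distribution $\cR_{2\delta}$ on the free variables, where
\[
\delta=\frac{\phi'q}{2(1-\phi)}\ge\frac{\phi}{4\Delta}=\kappa\eta.
\]

Call $\rho$ \emph{bad} if both alternatives of the theorem fail. For bad $\rho$,
the members of $\cD[\rho]$ are nonempty, so by Lemma~\ref{lemPack} this family has
a packing of weight at least $16u$. By Lemma~\ref{lemSprinkle}, with conditional
probability at least $1/n$ the term $\sigma$ contains $u$ disjoint members of
$\cD[\rho]$. In that case the event $E$ of Lemma~\ref{lemThin} occurs. Applying
that lemma for each value of $\pi$, we get
$\Pr[\rho\text{ is bad}]/n\le\Pr[E]\le2^{-u}$.
\end{proof}

\section{Local Encodings: Lower Bound}\label{secLB}

In this section we prove the general lower bound.

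\begin{theorem}\label{thmMain}
Let $\cJ$ be an $(r,\lambda)$-expander, and let $P$ be an $\ell$-robust system on
$\cJ$, where $8\lambda\le\ell\le\Delta$. Put
\[
M=350\,\Delta^3\,\lceil\log 4n\rceil\,(4m)^{2/\ell}.
\]
If a local encoding of $P$ has a resolution refutation of size $S$, then
\[
\log S>\frac{\lambda r}{6M^{4\lambda}}-4.
\]
\end{theorem}

Fix a refutation $\Pi$ of size $S$, and suppose that the inequality fails. Set
\[
\kappa=4\lambda,\qquad L=\lceil\log4n\rceil,\qquad s=\lceil\log4S\rceil,\qquad
w=(s+1)M^\kappa.
\]
Since $s+1\le\log S+4$, our assumption gives $3w\le\lambda r/2$. Thus \emph{every
set of at most $3w$ seed variables is small}. We also have $\Delta\le w$, so
$r\ge2$ and Lemma~\ref{lemClosure} applies.

We use Section~\ref{secDich} with this $\kappa$ and with
\[
\phi=\frac{\ell}{2e\Delta}\,(4m)^{-2/\ell}\le\frac12.
\]
Since $\kappa^2/\ell\le\ell/4\le\Delta/4$, we have
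$\Theta=4\Delta\kappa^2/\phi\le2e\Delta^3(4m)^{2/\ell}$, and therefore
\begin{equation}\label{eqM}
M\ge64L\Theta.
\end{equation}

The plan is as follows. We choose one restriction that is good for all lines of
$\Pi$. We then define what it means for a partial assignment to be safe for a
line, and show that safe assignments can be both extended and shrunk. Finally, we
carry a safe assignment from the empty clause to an axiom.

\subsection{The Restriction}

For each variable $y$ of the encoding, fix an index to which $f_y$ is local, and
call it the \emph{owner} of $y$ and of the literals $y$ and $\neg y$.

\begin{definition}[Blocking]
For a clause $C$, let $A_i(C)$ be the set of assignments in $P_i$ that falsify all
literals of $C$ owned by $i$. A term $T$ \emph{blocks $C$ at $i$} if
$\Vars(T)\subseteq J_i$ and no member of $A_i(C)$ contains $T$. Let $\cD_C$ be the
family of all terms that block $C$ at some index.
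\end{definition}

The members of $\cD_C$ have size at most $\Delta$.

\begin{lemma}\label{lemRho}
There is a term $\rho$ with the following two properties.
\begin{enumerate}
\item[(R1)] $|\Vars(\rho)\cap J_i|<\ell/2$ for every $i$.
\item[(R2)] Let $C$ be a clause of $\Pi$, and let $\beta$ be a term on variables
that are free in $\rho$. If $\rho\cup\beta$ contains no member of $\cD_C$, then
$\cD_C[\rho\cup\beta]$ has a $16L(s+1+|\beta|)$-cover.
\end{enumerate}
\end{lemma}

\begin{proof}
Draw $\rho\sim\cR_\phi$, and let $k=\lceil\ell/2\rceil$. For a fixed $i$, property
(R1) fails with probability at most
\[
\binom{\Delta}{k}\phi^k\le\Bigl(\frac{e\Delta\phi}{k}\Bigr)^k
\le(4m)^{-2k/\ell}\le\frac1{4m}.
\]

For (R2), fix $C$ and an arbitrary term $\beta$ of size $a$. Consider the family
\[
\cD=\{T\setminus\beta\;:\;T\in\cD_C\text{ is compatible with }\beta\}
\]
over the variables outside $\beta$. Apply Theorem~\ref{thmDich} to $\cD$ and to
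the part of $\rho$ on these variables, with $u=s+(a+1)L\le L(s+1+a)$. Whenever the
variables of $\beta$ are free in $\rho$, we have
$\cD[\rho]=\cD_C[\rho\cup\beta]$, and $\rho$ contains a member of $\cD$ exactly
when $\rho\cup\beta$ contains a member of $\cD_C$. So the pair $(C,\beta)$
violates (R2) with probability at most
\[
n2^{-u}\le\frac{n}{4S\,(4n)^{a+1}}.
\]
There are at most $S$ choices of $C$ and at most $(2n)^a$ terms of size $a$.
Summing over $a\ge0$, property (R2) fails with probability at most $1/8$. Hence
both properties hold with probability at least $5/8$.
\end{proof}

From now on we fix such a $\rho$.

\subsection{Safe Assignments}

\begin{definition}[Safety]
Let $Q\subseteq X$ be small, and let $\alpha\supseteq\rho$ be a term with
$\Vars(\alpha)=\Vars(\rho)\cup Z(Q)$. The pair $(Q,\alpha)$ is \emph{safe for} a
clause $C$ if:
\begin{enumerate}
\item[(S1)] $\alpha|_{J_i}\in A_i(C)$ for every $i\in\cl(Q)$; and
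\item[(S2)] no $T\in\cD_C$ with $|T\setminus\rho|\le\kappa$ is compatible with
$\alpha$.
\end{enumerate}
\end{definition}

\begin{lemma}\label{lemUnblocked}
If $(Q,\alpha)$ is safe for $C$, then for every $i\in[m]$ some member of $A_i(C)$
contains $\alpha|_{J_i}$. Consequently, $\alpha$ contains no member of $\cD_C$.
\end{lemma}

\begin{proof}
For $i\in\cl(Q)$ this is (S1). For any other $i$, the term $T=\alpha|_{J_i}$
satisfies $|T\setminus\rho|<\kappa$ by \eqref{eqOutside}. By (S2), it does not
block $C$ at $i$.
\end{proof}

\begin{lemma}[Extending]\label{lemExtend}
Let $(Q,\alpha)$ be safe for $C$, and let $Q'\supseteq Q$ be small. Then
$(Q',\alpha')$ is safe for $C$ for some $\alpha'\supseteq\alpha$.
\end{lemma}

\begin{proof}
By Lemma~\ref{lemClosure}, we have $\cl(Q)\subseteq\cl(Q')$, and the set
$K=\cl(Q')\setminus\cl(Q)$ has at most $r/2$ elements. Apply part (3) of that
lemma repeatedly, each time removing the index it provides and placing that index
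last among those remaining. This orders $K$ as $i_1,\ldots,i_k$ so that
\[
\bigl|J_{i_t}\cap\bigl(Z(Q)\cup J(\{i_1,\ldots,i_{t-1}\})\bigr)\bigr|<\kappa
\qquad\text{for every }t.
\]

We extend $\alpha$ to $J_{i_1},\ldots,J_{i_k}$ in this order. When we reach $i_t$,
let $T$ be the part of the current assignment on $J_{i_t}$. It is compatible with
$\alpha$, and $|T\setminus\rho|<\kappa$. By (S2), some member of $A_{i_t}(C)$
contains $T$, and we assign $J_{i_t}$ according to that member. At the end we give
arbitrary values to the variables of $Q'$ that are still unassigned.

The resulting term $\alpha'$ satisfies (S1) by construction. It satisfies (S2)
because it extends $\alpha$.
\end{proof}

The next lemma is where the covers are used. Querying a whole cover at once would
be wasteful, because it may have many more large members than small ones. We
therefore postpone each member of size $j$ for $j$ rounds. A large member arrives
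later, but it accounts for proportionally more variables.

\begin{lemma}[Shrinking]\label{lemShrink}
Let $C$ be a clause of $\Pi$, and let $(Q,\alpha)$ be safe for $C$, with
$|Q|\le2w$. Then some pair $(W,\alpha')$ with $|W|\le w$ is safe for $C$.
\end{lemma}

\begin{proof}
We construct sets $\emptyset=W_0\subseteq W_1\subseteq\cdots\subseteq W_\kappa$ of
variables free in $\rho$, and terms
$\alpha=\alpha_0\subseteq\alpha_1\subseteq\cdots\subseteq\alpha_\kappa$. We
maintain that $(Q\cup W_t,\alpha_t)$ is safe for $C$ and that
\begin{equation}\label{eqGrowth}
s+1+|W_t|\le(s+1)M^t.
\end{equation}
Write $\beta_t=\alpha_t|_{W_t}$.

Suppose that stage $t<\kappa$ has been reached. By Lemma~\ref{lemUnblocked}, the
term $\rho\cup\beta_t$ contains no member of $\cD_C$. By (R2) and
\eqref{eqGrowth}, the family $\cD_C[\rho\cup\beta_t]$ has a $16L(s+1)M^t$-cover
$\cG_t$. Obtain $W_{t+1}$ by adding to $W_t$, for each $j=1,\ldots,t+1$, the
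variables of all members of size $j$ of $\cG_{t+1-j}$. Then
\begin{align*}
s+1+|W_{t+1}|
&\le(s+1)M^t+\sum_{j=1}^{t+1}j\cdot16L(s+1)M^{t+1-j}\,\Theta^j\\
&\le(s+1)M^{t+1}\Bigl(\frac1M+16L\sum_{j\ge1}j\,(\Theta/M)^j\Bigr).
\end{align*}
By \eqref{eqM}, the last sum is at most $2\Theta/M\le1/(32L)$. So the expression
in parentheses is at most $1$, and \eqref{eqGrowth} holds for $t+1$. In particular
$|Q\cup W_{t+1}|\le3w$, and Lemma~\ref{lemExtend} provides $\alpha_{t+1}$.

We claim that no $T\in\cD_C$ with $|T\setminus\rho|\le\kappa$ is compatible with
$\rho\cup\beta_\kappa$. Suppose that $T$ is such a term. Let
$t\in\{0,\ldots,\kappa\}$ be the largest index with $|\Vars(T)\cap W_t|\ge t$. The
residue $T\setminus(\rho\cup\beta_t)$ has size at most $\kappa-t$, and it is
nonempty by Lemma~\ref{lemUnblocked}. Hence $t<\kappa$, and the residue belongs to
$\cD_C[\rho\cup\beta_t]$. It therefore contains a member of $\cG_t$ of some size
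$j$ with $1\le j\le\kappa-t$. The variables of this member lie in
$W_{t+j}\setminus W_t$. So $|\Vars(T)\cap W_{t+j}|\ge t+j$, which contradicts the
choice of $t$.

Let $W=W_\kappa$. Since $\cl(W)\subseteq\cl(Q\cup W)$, we may define $\alpha'$ as
the part of $\alpha_\kappa$ on $\Vars(\rho)\cup Z(W)$. The pair $(W,\alpha')$
inherits (S1) from $(Q\cup W,\alpha_\kappa)$. It satisfies (S2) by the claim,
because $\alpha'\supseteq\rho\cup\beta_\kappa$. Finally, $|W|\le w$ by
\eqref{eqGrowth}.
\end{proof}

\subsection{Proof of the Lower Bound}

\begin{proof}[Proof of Theorem~\ref{thmMain}]
Call a clause of $\Pi$ \emph{reachable} if some pair $(Q,\alpha)$ with $|Q|\le w$
is safe for it.

\emph{The empty clause is reachable.} We have $\cl(\emptyset)=\emptyset$, so (S1)
is vacuous for the pair $(\emptyset,\rho)$. Let $T$ be a term with
$\Vars(T)\subseteq J_i$ and $|T\setminus\rho|\le\kappa$. By (R1),
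$|T|<\ell/2+\kappa\le\ell$. By robustness, $T$ is contained in a member of
$P_i=A_i(\Box)$, so it does not block $\Box$ at $i$. This gives (S2).

\emph{A reachable derived clause has a reachable premise.} Let $(Q,\alpha)$ be
safe for $C$, with $|Q|\le w$. If $C$ is a weakening of $C'$, then
$A_i(C')\supseteq A_i(C)$ for all $i$, and the same pair is safe for $C'$.

Now let $C$ be obtained by resolving on a variable $y$ with owner $i$. Put
$Q'=Q\cup J_i$, so that $|Q'|\le2w$ and $i\in\cl(Q')$. By Lemma~\ref{lemExtend},
some pair $(Q',\alpha')$ is safe for $C$. The assignment $\alpha'|_{J_i}$
falsifies one literal $z\in\{y,\neg y\}$. Let $C'\subseteq C\cup\{z\}$ be the
premise containing $z$. We check that $(Q',\alpha')$ is safe for $C'$.
\begin{itemize}
\item For $i'\ne i$ we have $A_{i'}(C')\supseteq A_{i'}(C)$. So (S1) persists at
$i'$, and every term that blocks $C'$ at $i'$ also blocks $C$.
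\item At $i$ we have $\alpha'|_{J_i}\in A_i(C')$. This gives (S1) at $i$, and it
shows that no term compatible with $\alpha'$ blocks $C'$ at $i$.
\end{itemize}
By Lemma~\ref{lemShrink}, the clause $C'$ is reachable.

\emph{No clause of the encoding is reachable.} Suppose that such a clause $C$ is
reachable, and let $i$ be the index given by Definition~\ref{defEnc}. By
Lemma~\ref{lemExtend}, there is a pair $(Q,\alpha)$ that is safe for $C$ and has
$J_i\subseteq Q$. Then $\alpha|_{J_i}\in P_i$, so $\alpha|_{J_i}$ satisfies some
literal $z$ of $C$. Let $i'$ be the owner of $z$. By Lemma~\ref{lemUnblocked},
some $a\in A_{i'}(C)$ contains $\alpha|_{J_{i'}}$. The function of $z$ is local to
both $i$ and $i'$. It therefore depends only on $J_i\cap J_{i'}$, where $a$ and
$\alpha$ agree. So $a$ satisfies $z$, contrary to the definition of $A_{i'}(C)$.

By the first statement, $\Pi$ has an earliest reachable clause. By the other two,
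this clause is neither derived nor a clause of the encoding. This contradiction
proves the theorem.
\end{proof}

\section{Random Generators}\label{secRandom}

It remains to choose the parameters. From now on, $J_1,\ldots,J_m$ are independent
uniformly random $\Delta$-subsets of $X$. The following standard estimate is
proved in the Appendix.

\begin{lemma}\label{lemRandom}
Let $1\le\lambda\le\Delta\le n/2$. With probability at least $1-2/n$, the sequence
$\cJ$ is an $(r,\lambda)$-expander for
\[
r=\frac{n}{6\Delta^2(mn)^{1/\lambda}}.
\]
\end{lemma}

Suppose that this event occurs and that $8\lambda\le\ell\le\Delta$. By
Theorem~\ref{thmMain}, every refutation of a local encoding of an $\ell$-robust
system on $\cJ$ has a size $S$ satisfying
\begin{equation}\label{eqFinal}
\log S+4>\frac{n}{36\,\Delta^2\,(mn)^{1/\lambda}\,M^{4\lambda}}.
\end{equation}
The event depends only on $\cJ$, so this covers all base functions and all strings
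$b$ at once.

\begin{proof}[Proof of Main Result 1]
Take
\[
\lambda=\Bigl\lceil\frac{4(c+1)}{\eps}\Bigr\rceil,\qquad
\ell_0=\Bigl\lceil\frac{32\lambda c}{\eps}\Bigr\rceil,\qquad
\gamma=\frac{\eps}{4(12\lambda+2)}.
\]
Then $\ell\ge8\lambda$, and
\[
(mn)^{1/\lambda}\le n^{\eps/4},\qquad(4m)^{8\lambda/\ell}\le4n^{\eps/4},\qquad
\Delta^{12\lambda+2}\le n^{\eps/4}.
\]
The remaining factors in the denominator of \eqref{eqFinal} are polylogarithmic in
$n$. Hence $\log S\ge n^{1-3\eps/4-o(1)}$, which exceeds $n^{1-\eps}$ for large
$n$.
\end{proof}

\begin{proof}[Proof of Main Result 2]
Take
\[
\gamma=\frac{\eps^2}{128(3d+2)},\qquad
\lambda=\Bigl\lceil\frac{8\gamma}{\eps}\cdot\frac{\log n}{\log\log n}\Bigr\rceil.
\]
For large $n$ we have $8\lambda\le\ell$ and $mn\le n^{2\gamma\log n/\log\log n}$.
The latter gives $(mn)^{1/\lambda}\le n^{\eps/4}$. Since $\ell\ge\log^2n$, we also
have $(4m)^{2/\ell}\le2$, and so $M\le(\log n)^{3d+2}$. Therefore
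\[
M^{4\lambda}\le n^{32\gamma(3d+2)/\eps+o(1)}=n^{\eps/4+o(1)}.
\]
Now \eqref{eqFinal} gives $\log S\ge n^{1-\eps/2-o(1)}$, which exceeds
$n^{1-\eps}$ for large $n$.
\end{proof}

\section{Conclusion}

We have shown that Nisan--Wigderson generators on random graphs, with any
sufficiently robust base functions, are exponentially hard for resolution at every
polynomial stretch and somewhat beyond. This holds for the functional encoding and
for all other local encodings. The proof uses robustness only for the value that
each output is required to take. So it applies equally to random $\Delta$-CNF
formulas with polynomially many clauses and large enough $\Delta$, extended by
variables for all functions of the variables of any single clause.

Our method does not reach stretch $2^{n^{\Omega(1)}}$. The loss $M^{4\lambda}$ is
exponential in $\lambda$, and our expanders need $\lambda$ of order at least
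$\log m/\log n$. For the same reason, Theorem~\ref{thmMain} needs expanders with a
small additive loss, which we have obtained only by a random choice.

It would also be interesting to pass the quadratic barrier for the functional
encoding in $k$-DNF resolution or in polynomial calculus. Our argument relies on
each blocking term lying inside a single set $J_i$, and this is no longer the case
when a line can contain conjunctions of functions of different outputs.

\appendix

\section{Expanders}

\subsection{Closures}

\begin{proof}[Proof of Lemma~\ref{lemClosure}]
Put $D=\Delta-2\lambda$. For $I\subseteq[m]$ with $|I|\le r$, define
\[
h_Q(I)=|J(I)\setminus Q|-D|I|.
\]
Among the sets that minimize $h_Q$, let $\cl(Q)$ be one of largest cardinality.

(1) By expansion, $h_Q(I)\ge\lambda|I|-|Q|$. The minimum of $h_Q$ is at most
$h_Q(\emptyset)=0$. Hence $|\cl(Q)|\le|Q|/\lambda\le r/2$.

(2) Let $I=\cl(Q)$ and $I'=\cl(Q')$, so that $|I\cup I'|\le r$. Then
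\begin{align*}
h_{Q'}(I\cup I')-h_{Q'}(I')
&=\bigl|J(I)\setminus(Q'\cup J(I'))\bigr|-D|I\setminus I'|\\
&\le\bigl|J(I)\setminus(Q\cup J(I\cap I'))\bigr|-D|I\setminus I'|\\
&=h_Q(I)-h_Q(I\cap I')\le0.
\end{align*}
So $I\cup I'$ minimizes $h_{Q'}$. By the choice of $I'$, we get $I\subseteq I'$.

(3) The set $\cl(Q)\cup K$ has at most $r$ elements and is larger than $\cl(Q)$,
so it does not minimize $h_Q$. This means that $|J(K)\setminus Z(Q)|>D|K|$. The
sets $J_i$ with $i\in K$ have total size $\Delta|K|$. Hence the number of
variables outside $Z(Q)$ that lie in exactly one of them is at least
\[
2|J(K)\setminus Z(Q)|-\Delta|K|>(\Delta-4\lambda)|K|.
\]
Some $J_i$ with $i\in K$ contains more than $\Delta-4\lambda$ of these variables,
and this index $i$ is as required.
\end{proof}

\subsection{Random Expanders}

\begin{proof}[Proof of Lemma~\ref{lemRandom}]
Fix $I$ with $1\le|I|=t\le r$. Generate the sets $J_i$ for $i\in I$ one after
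another, each by $\Delta$ draws without replacement. Call a draw a \emph{repeat}
if its variable occurs in an earlier set. Given the previous draws, a draw is a
repeat with probability at most $\Delta t/(n-\Delta)\le2\Delta r/n$.

If $|J(I)|<(\Delta-\lambda)t$, then there are at least $\lambda t$ repeats. The
probability of this is at most
\[
\binom{\Delta t}{\lambda t}\Bigl(\frac{2\Delta r}{n}\Bigr)^{\lambda t}
\le\Bigl(\frac{6\Delta^2r}{n}\Bigr)^{\lambda t}=(mn)^{-t}.
\]
There are at most $m^t$ sets $I$ of size $t$, and $\sum_{t\ge1}n^{-t}\le2/n$.
\end{proof}

\end{document}
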